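\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Ex}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\sm}{\prec\prec}

\title[Uniqueness of the symmetric structure]{Uniqueness of the symmetric
structure of non-commutative spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M$ be an infinite dimensional semi-finite factor, and let $E$ and $F$ be
separable symmetric Banach function spaces. We prove that if $E(\M)$ and
$F(\M)$ are isomorphic as Banach spaces, then they consist of the same
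operators. No assumption is made on convexity, concavity or Boyd indices. For
$\M=B(\ell_2)$, this solves a problem of Pe\l czy\'nski: every separable
symmetrically normed ideal has a unique symmetric structure. We also show that
the statement fails for non-separable ideals.
\end{abstract}

\maketitle

\section{Introduction}

How much of a rearrangement invariant space can be recovered from its
isomorphism class is an old question of Banach space theory. The spaces
$\ell_p$ and $L_p[0,1]$ determine their symmetric structure, and so do many
others (see \cite{LT}, \cite{JMST} and \cite{Ka2}). There is no general
theorem of this kind, as was shown by Lindenstrauss \cite{Li} for sequences and
by Johnson, Maurey, Schechtman and Tzafriri \cite{JMST} for functions.

\begin{theorem}\label{classical}
There are distinct separable symmetric sequence spaces which are isomorphic as
Banach spaces. The same is true of separable rearrangement invariant spaces on
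$[0,1]$.
\end{theorem}

A symmetric sequence space $E$ also defines the ideal $C_E$ of compact
operators on $\ell_2$ whose singular values belong to $E$. Pe\l czy\'nski asked
whether these ideals are more rigid than the sequence spaces (see \cite{Ar1}
and \cite{Ar2}):
\begin{quote}
\emph{If $E$ and $F$ are separable and $C_E$ is isomorphic to $C_F$, must $E$
be equal to $F$?}
\end{quote}
The closest earlier work is that of Arazy \cite{Ar1}, who analyzed basic
sequences in $C_E$ and gave a positive answer under additional hypotheses on
$E$. Embeddings between ideals were studied further in \cite{HSS} and, for
Lorentz ideals, in \cite{GHSY}. The question makes equal sense for the spaces
$E(\M)$ associated with a factor of type II. Here the comparison of different
algebras has received much attention, notably in the work of Haagerup,
Rosenthal and Sukochev \cite{HRS} on $L_p$-spaces. We are not aware of an
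earlier answer for arbitrary $E$ over any infinite dimensional factor.

Our principal result, Theorem~\ref{main}, is that Theorem~\ref{classical} has
no counterpart over factors. If $\M$ is of type I$_\infty$, II$_1$ or
II$_\infty$, and $E$ and $F$ are separable, then $E(\M)$ is isomorphic to
$F(\M)$ only when $E(\M)=F(\M)$. It is even enough that each space be
isomorphic to a complemented subspace of the other. In particular,
Pe\l czy\'nski's problem has a positive answer. As an application, we show that
the Hilbert--Schmidt class is the only separable ideal which embeds
complementably into a separable symmetric space over a non-commutative
probability space. We also construct a continuum of distinct non-separable
ideals that are all isomorphic.

The method comes from Randrianantoanina's work \cite{Ra1} on copies of $\ell_p$
in non-commutative Lorentz spaces. There, a Kadec--Pe\l czy\'nski dichotomy
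separates sequences that are detected by the measure topology from sequences
that are almost disjoint. Rademacher sums are then compared, by means of the
non-commutative Khintchine inequality, with the same vectors placed in a row of
a matrix or in disjoint corners. We apply this scheme to the images of matrix
units under an isomorphism. If the images are detected in measure, the
Khintchine inequality gives a lower estimate for the norm. If they are not, the
rows or the columns of a matrix can be disjointified. The main new point is
that, once its columns are disjointified, a matrix of rank one cannot be told
apart from a matrix with orthogonal columns. This forces the space to be
Hilbertian.

The paper has two further sections. Section~2 fixes the notation and contains
the lower estimates and the disjointification of sequences. Section~3 treats
matrices with disjointified columns, the main theorem and its applications.

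\section{Definitions and Preliminaries}

Scalars are complex, and $|\lambda|_2$ is the Euclidean norm of
$\lambda\in\mathbb C^n$. The letters $\e_i$, $\e_i'$ denote independent random
signs, and $\Ex$ denotes expectation. Throughout, $\N$ is a von Neumann algebra
with a faithful normal semi-finite trace. All traces are written $\tau$. On a
factor of type I we use the standard trace, and on a factor of type II$_1$ the
tracial state. A projection $p$ is called \emph{finite} if $\tau(p)<\infty$,
and we put $p^\perp=\one-p$.

For a $\tau$-measurable operator $x$, let $\mu_t(x)$ be its generalized
singular value function and let $K_t(x)=\int_0^t\mu_s(x)\,ds$. We write
$x\sm y$ if $K_t(x)\le K_t(y)$ for all $t>0$. We recall from \cite{FK} that
$K_t$ is a norm on $L_1(\N)+\N$, and that
\begin{gather}
\mu_{s+t}(x+y)\le\mu_s(x)+\mu_t(y),\qquad
\mu_{s+t}(xy)\le\mu_s(x)\mu_t(y),\label{FK1}\\
\|xy\|_1\le\int_0^\infty\mu_t(x)\mu_t(y)\,dt.\label{FK2}
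\end{gather}

By a \emph{symmetric space} we mean a non-zero Banach function space $E$ on
$(0,\infty)$ such that $f\in E$ and $g\sm f$ imply $g\in E$ and
$\|g\|_E\le\|f\|_E$. Every separable rearrangement invariant space has this
property, and so does its K\"othe dual $E^\times$. Dilations satisfy
$\|f(\cdot/s)\|_E\le\max(1,s)\|f\|_E$. The fundamental function
$\varphi_E(t)=\|\chi_{(0,t)}\|_E$ is non-decreasing, and
$\varphi_E(t)\varphi_{E^\times}(t)=t$.

The Banach space $E(\N)$ consists of the operators $x$ with $\mu(x)\in E$, and
is normed by $\|x\|_E=\|\mu(x)\|_E$. For a finite projection $p$,
\begin{equation}\label{corner}
\max\{\|px\|_1,\|xp\|_1\}\le K_{\tau(p)}(x)
\le\varphi_{E^\times}(\tau(p))\|x\|_E .
\end{equation}
If $E$ is separable, then $E(\N)^*=E^\times(\N)$ under the pairing $\tau(xy)$.
Moreover, $p_ixp_i\to pxp$ in norm whenever $x\in E(\N)$ and the projections
$p_i$ increase to $p$. For these facts see \cite{DDP} and \cite{DPS}.

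For $h>0$ and $\lambda\in\mathbb C^n$, we set
\[
\|\lambda\|_{E,h}=\Big\|\sum_{k=1}^n\lambda_k\chi_{((k-1)h,kh)}\Big\|_E .
\]
Averaging over intervals is contractive on $E$. Hence the norms
$\|\cdot\|_{E,h}$ and $\|\cdot\|_{E^\times,h}$ are dual to each other for the
pairing $h\sum\lambda_k\nu_k$. If $x$ is a scalar matrix, then $\|x\|_{E,h}$
means the norm of its sequence of singular values.

\begin{definition}
Let $E$ and $F$ be symmetric spaces. We write $E\preceq_\infty F$ if there is a
constant $C$ such that $\|\lambda\|_{E,1}\le C\|\lambda\|_{F,1}$ for all $n$
and all $\lambda\in\mathbb C^n$. We write $E\preceq_0F$ if there is a constant
$C$ such that $\|f\|_E\le C\|f\|_F$ for all dyadic step functions $f$ on
$(0,1)$. The associated equivalence relations are denoted by $\approx_\infty$
and $\approx_0$.
\end{definition}

For both relations, $E\preceq F$ is equivalent to $F^\times\preceq E^\times$.
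Suppose that $E$ and $F$ are separable. By density of step functions,
$E\approx_\infty F$ implies that $E$ and $F$ define the same ideal of
$B(\ell_2)$, while $E\approx_0F$ implies that they agree on $(0,1)$. The two
conditions together imply $E=F$, because $\|f\|_E$ is equivalent to
$\|\mu(f)\chi_{(0,1)}\|_E+\|(\mu_k(f))_{k\ge1}\|_{E,1}$.

\begin{remarks}\label{extend}
There is no loss in working on $(0,\infty)$.

(i) If $G$ is a separable symmetric sequence space, then the norm
\[
\|f\|_E=\Big\|\Big(\int_{k-1}^k\mu_t(f)\,dt\Big)_{k\ge1}\Big\|_G
+\|\mu(f)\chi_{(0,1)}\|_2
\]
defines a separable symmetric space with $E(B(\ell_2))=C_G$ and
$E\approx_0L_2$.

(ii) If $G$ is a separable rearrangement invariant space on $(0,1)$, then the
norm $\|f\|_E=\|\mu(f)\chi_{(0,1)}\|_G+\|f\|_{L_1+L_2}$ defines a separable
symmetric space which agrees with $G$ on $(0,1)$ and satisfies
$E\approx_\infty L_2$.
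\end{remarks}

A finite family $(z_i)$ in $\N$ is called \emph{admissible} if
$\sum z_i^*z_i\le\one$ and $\sum z_iz_i^*\le\one$. We use the Khintchine
inequality of Lust-Piquard and Pisier \cite{LPP} in the following dual form.
There is an absolute constant $\gamma$ such that, for $a_i\in L_1(\N)$,
\begin{equation}\label{Kh}
\Ex\Big\|\sum_i\e_ia_i\Big\|_1\le
\sup_{(z_i)\ \mathrm{admissible}}\Big|\sum_i\tau(a_iz_i)\Big|
\le\gamma\,\Ex\Big\|\sum_i\e_ia_i\Big\|_1 .
\end{equation}
In particular, $(\sum\|a_i\|_1^2)^{1/2}\le\gamma\,\Ex\|\sum\e_ia_i\|_1$.

\smallskip

Our first two propositions give lower estimates for families that do not vanish
in measure.

\begin{proposition}\label{large}
Let $X$ and $Y$ be symmetric spaces, and assume that $\N$ has no minimal
projections. Let $(y_r)$ be a sequence in $Y(\N)$ such that
$\inf_rK_1(y_r)>0$ and $\|\sum\lambda_ry_r\|_Y\le\|\lambda\|_{X,1}$ for every
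finite sequence $\lambda$. Then $Y\preceq_\infty X$ or $L_2\preceq_\infty X$.
\end{proposition}

\begin{proof}
The hypotheses pass to subsequences and to adjoints. Suppose first that
$\|py_r\|_1+\|y_rp\|_1$ does not tend to zero for some finite projection $p$.
We may assume that $\|py_r\|_1\ge c>0$ for all $r$. By \eqref{Kh} and
\eqref{corner},
\[
c|\lambda|_2\le\gamma\,\Ex\Big\|p\sum_r\e_r\lambda_ry_r\Big\|_1
\le\gamma\varphi_{Y^\times}(\tau(p))\|\lambda\|_{X,1},
\]
so $L_2\preceq_\infty X$.

Suppose now that $\|py_r\|_1+\|y_rp\|_1\to0$ for every finite $p$, and let
$0<c<\inf_r K_1(y_r)$. Since $\N$ has no minimal projections, there are
contractions $z_r$, with left and right supports of trace at most $1$, such
that $\tau(y_rz_r)>c$. We pass to a subsequence and define operators $z_r'$ by
induction. Let $p_r$ be the supremum of the left and right supports of
$z_1',\dots,z_{r-1}'$. Take the next term $y_r$ so that
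$\|p_ry_r\|_1+\|y_rp_r\|_1<c/2$, and put $z_r'=p_r^\perp z_rp_r^\perp$. After
multiplying $z_r'$ by a scalar of modulus one, we have $\tau(y_rz_r')\ge c/2$.

The contractions $z_r'$ are disjoint on both sides, and their supports have
trace at most $1$. Hence $\|\sum\nu_rz_r'\|_{Y^\times}\le\|\nu\|_{Y^\times,1}$.
For non-negative $\lambda$ and $\nu$, it follows that
\[
\frac c2\sum_r\lambda_r\nu_r\le
\Ex\,\tau\Big(\sum_r\e_r\lambda_ry_r\sum_s\e_s\nu_sz_s'\Big)
\le\|\lambda\|_{X,1}\|\nu\|_{Y^\times,1}.
\]
Thus $Y\preceq_\infty X$.
\end{proof}

The division into two cases in the next proof is modelled on the commutative
arguments of \cite{JMST}.

\begin{proposition}\label{small}
Let $X$ and $Y$ be symmetric spaces, let $p\in\N$ be a finite projection, and
let $c>0$. Suppose that for infinitely many $N$ of the form $2^r$ there are
$y_1,\dots,y_N\in Y(\N)$ such that
\[
\Ex\Big\|p\sum_i\e_iy_i\Big\|_1>c\quad\text{and}\quad
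\Big\|\sum_i\lambda_iy_i\Big\|_Y\le\|\lambda\|_{X,1/N}\quad
(\lambda\in\mathbb C^N).
\]
Then $Y\preceq_0X$ or $L_2\preceq_0X$.
\end{proposition}

\begin{proof}
Put $\psi=\varphi_{Y^\times}$ and $\psi(0)=0$. If $\varphi_X(0+)>0$, then the
norm of $X$ dominates that of $L_\infty$, so $L_2\preceq_0X$. If $\psi(0+)>0$,
then $\varphi_Y(t)\le t/\psi(0+)$, so $Y\preceq_0L_1\preceq_0X$. We therefore
assume that $\varphi_X(0+)=\psi(0+)=0$.

For each $N$ as in the statement, \eqref{Kh} provides an admissible family
$(z_i)$ with $|\sum\tau(py_iz_i)|\ge c$. Replacing $z_i$ by $z_ip$, we may
assume that $z_i=z_ip$. Then $\sum\|z_i\|_2^2\le\tau(p)$. For $\delta>0$, write
\[
z_i=z_i'+z_i'',\qquad z_i'=z_i\chi_{(\delta,\infty)}(|z_i|).
\]
Both $(z_i')$ and $(z_i'')$ are admissible.

\smallskip\noindent
\emph{Case 1: for some $\delta>0$, we have $\sum_i|\tau(y_iz_i')|\ge c/2$ for
infinitely many $N$.}

Multiplying by scalars of modulus one, we may assume that
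$\theta_i=\tau(y_iz_i')\ge0$. By \eqref{Kh} and \eqref{corner}, for every set
$A$ of indices,
\[
\sum_{i\in A}\theta_i\le\gamma\psi(\tau(p))\varphi_X(|A|/N).
\]
Fix a negative power $\eta$ of $2$, independent of $N$, such that the right
side is at most $c/8$ when $|A|\le\eta N$. Let $s_i$ be the trace of the right
support of $z_i'$, so that $\sum s_i\le\tau(p)/\delta^2$. Put
$M=\max\{1,\tau(p)/(\delta^2\eta)\}$.

At most $\eta N$ indices satisfy $s_i>M/N$, and they contribute at most $c/8$
to $\sum\theta_i$. The indices with $\theta_i<c/(8N)$ also contribute at most
$c/8$. The remaining indices contribute at least $c/4$, so there are more than
$\eta N$ of them. After renumbering,
\[
s_i\le M/N\quad\text{and}\quad\theta_i\ge c/(8N)\qquad(i\le\eta N).
\]

Let $f\ge0$ be a non-increasing dyadic step function on $(0,1)$, and put
$g=f(\cdot/\eta)$. Take $N$ so large that $g$ is constant on each interval
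$((i-1)/N,i/N)$, and call its value there $\lambda_i$. Let
$Z=\sum_{i\le\eta N}\e_i\lambda_iy_i$. For $j\le\eta N$, the supremum $q_j$ of
the right supports of $z_1',\dots,z_j'$ has trace at most $Mj/N$. Hence
\[
\frac c8K_{j/N}(g)\le\sum_{i\le j}\lambda_i\tau(q_jy_iz_i')
\le\gamma\,\Ex\|q_jZ\|_1\le\gamma M\,\Ex K_{j/N}(Z).
\]
The function $K_t(g)$ is affine between the points $j/N$ and constant for
$t\ge\eta$, while $\Ex K_t(Z)$ is concave and non-decreasing. Therefore
$g\sm8\gamma Mc^{-1}\Ex\mu(Z)$, and
\[
\eta\|f\|_Y\le\|g\|_Y\le8\gamma Mc^{-1}\Ex\|Z\|_Y\le8\gamma Mc^{-1}\|f\|_X .
\]
Thus $Y\preceq_0X$.

\smallskip\noindent
\emph{Case 2: for every $\delta>0$, we have $\sum_i|\tau(y_iz_i'')|\ge c/2$ for
all large $N$ under consideration.}

Again we may assume that $\theta_i=\tau(y_iz_i'')\ge0$. Let $f\ge0$ be a dyadic
step function on $(0,1)$ with $\|f\|_2=1$. Let $\lambda_1,\dots,\lambda_N$ be
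independent random variables with the distribution of $f$. With probability
tending to one, each value of $f$ occurs at most twice as often as expected,
and then $\|\lambda\|_{X,1/N}\le2\|f\|_X$. Since $f$ is bounded,
\begin{equation}\label{LLN}
\limsup_N\Ex\|\lambda\|_{X,1/N}\le2\|f\|_X .
\end{equation}
Define
\[
W_1=\sum_i(\lambda_i^2-1)z_i''^*z_i'',\qquad
W_2=\sum_i(\lambda_i^2-1)z_i''z_i''^*,
\]
and let $q_j=\chi_{(1,\infty)}(W_j)$ for $j=1,2$. Note that $q_1\le p$. The
variables $\lambda_i^2-1$ are independent and centered, and
$\|z_i''\|_\infty\le\delta$. Hence
\begin{equation}\label{smalltrace}
\Ex\,\tau(q_j)\le\Ex\|W_j\|_2^2\le\|f\|_\infty^4\sum_i\tau(|z_i''|^4)
\le\|f\|_\infty^4\delta^2\tau(p).
\end{equation}

Put $v_i=\lambda_iq_2^\perp z_i''q_1^\perp$. Then $v_i=v_ip$. The family
$(v_i/\sqrt2)$ is admissible, because
$\sum v_i^*v_i\le q_1^\perp(W_1+\one)q_1^\perp\le2$, and likewise for
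$\sum v_iv_i^*$. We have
\[
\sum_i\lambda_i^2\theta_i=\sum_i\lambda_i\tau(py_iv_i)
+\sum_i\lambda_i^2\tau(y_iq_2z_i'')
+\sum_i\lambda_i^2\tau(q_1y_iq_2^\perp z_i'').
\]
For fixed $\lambda$, we apply \eqref{Kh} and \eqref{corner} to each of the
three sums. This gives
\[
\sum_i\lambda_i^2\theta_i\le\sqrt2\gamma\psi(\tau(p))\|\lambda\|_{X,1/N}
+\gamma\|f\|_\infty^2\varphi_X(1)\sum_{j=1}^2\psi(\tau(q_j)).
\]
The left side has expectation at least $c/2$. Also
$\psi(s)\le\psi(s_0)(1+s/s_0)$ for every $s_0>0$. Take expectations and use
\eqref{LLN} and \eqref{smalltrace}. Letting $N\to\infty$, then $\delta\to0$,
and finally $s_0\to0$, we obtain
$c/2\le2\sqrt2\gamma\psi(\tau(p))\|f\|_X$. Thus $L_2\preceq_0X$.
\end{proof}

We turn to families that do vanish in measure. The following is a version for
dual pairs of the Kadec--Pe\l czy\'nski disjointification used in \cite{Ra1}
and \cite{Ra2}.

\begin{proposition}\label{disjoint}
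Let $E$ be a separable symmetric space, let $n\ge1$ and let $\eta>0$. For
$l\le n$, let $\mathcal A_l$ be a bounded set of $n$-tuples
$(a_k,b_k)_{k\le n}$ of elements of $E(\N)\times E^\times(\N)$. Suppose that
\begin{equation}\label{locnull}
\inf_{\mathcal A_l}\sum_k\big(\|pa_k\|_1+\|a_kp\|_1\big)=0
\quad\text{for every $l$ and every finite projection $p$},
\end{equation}
or that the same holds with $b_k$ in place of $a_k$. Then there are tuples
$(a_{kl},b_{kl})_{k\le n}\in\mathcal A_l$ and mutually orthogonal projections
$q_1,\dots,q_n$ such that
\begin{equation}\label{carry}
|\tau(a_{kl}b_{kl})-\tau(q_la_{kl}q_lb_{kl})|<\eta\qquad(k,l\le n).
\end{equation}
\end{proposition}

\begin{proof}
If $q'\le q$ are projections, then $qaq-q'aq'=(q-q')aq+q'a(q-q')$. So, by
\eqref{FK2},
\begin{equation}\label{shrink}
|\tau(qaqb)-\tau(q'aq'b)|\le2\int_0^{\tau(q-q')}\mu_t(a)\mu_t(b)\,dt .
\end{equation}

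Suppose that the first $l-1$ tuples and finite projections
$q_1,\dots,q_{l-1}$ have been chosen so that \eqref{carry} holds for them. Put
$p=\sum_{j<l}q_j$ and let $\theta>0$. For a tuple in $\mathcal A_l$, write
$c_k$ for the member of the pair $(a_k,b_k)$ to which the hypothesis applies,
and $d_k$ for the other member. Choose the tuple so that $\|pc_k\|_1$ and
$\|c_kp\|_1$ are at most $\theta^2$ for all $k$. For $j<l$, set
\[
q_j'=q_j-\bigvee_{k\le n}\Big(\chi_{(\theta,\infty)}(|c_kq_j|)\vee
\chi_{(\theta,\infty)}(|c_k^*q_j|)\Big).
\]
Then $\tau(q_j-q_j')\le2n\theta$, and $c_kq_j'$ and $q_j'c_k$ have operator
norm at most $\theta$. Let $p'=\sum_{j<l}q_j'$. The operator
\[
c_k-p'^\perp c_kp'^\perp=p'c_k+p'^\perp c_kp'
\]
is a sum of two operators of norm at most $n\theta$ whose supports have trace
at most $\tau(p)$. Consequently,
\[
|\tau(a_kb_k)-\tau(p'^\perp a_kp'^\perp b_k)|\le2n\theta K_{\tau(p)}(d_k).
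\]
Since $\mathcal A_l$ is bounded, this is less than $\eta$ when $\theta$ is
small. By \eqref{shrink}, for small $\theta$ the earlier inequalities
\eqref{carry} also remain true when $q_j$ is replaced by $q_j'$. We make this
replacement. As $E$ is separable, a sufficiently large finite projection
$q_l\le p'^\perp$ satisfies \eqref{carry}. This completes the induction.
\end{proof}

The last lemma of this section is a linear form of subsequence splitting in
$L_1$. Fix a free ultrafilter $\omega$ on $\mathbb N$, and put
$\Omega_R=[1/R,R]$ for $R\ge1$. Complements are taken in $(0,\infty)$. For a
bounded sequence $c=(c_j)$ in $L_1(\N)$, define
\[
\rho(c)=\lim_{R\to\infty}\lim_{j\to\omega}\int_{\Omega_R}\mu_t(c_j)\,dt,\qquad
\sigma(c)=\lim_{R\to\infty}\lim_{j\to\omega}\int_{\Omega_R^c}\mu_t(c_j)\,dt .
\]

\begin{lemma}\label{split}
If $\N$ has no minimal projections, there are linear functionals $\tau_0$ and
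$\tau_1$ on the bounded sequences in $L_1(\N)$ such that
\[
\lim_{j\to\omega}\tau(c_j)=\tau_0(c)+\tau_1(c),\qquad
|\tau_0|\le\rho,\qquad|\tau_1|\le\sigma .
\]
\end{lemma}

\begin{proof}
We use the following inequality (compare \cite{KS}): for $x,y\in L_1(\N)$ and
$0<2s<t\le\infty$,
\begin{equation}\label{KS}
\int_{2s}^t\mu(x+y)\le\int_s^t\mu(x)+\int_s^t\mu(y).
\end{equation}
To see this, write $x=x'+x''$, where the support of $x'$ has trace at most $s$
and $\mu_u(x'')=\mu_{u+s}(x)$. Do the same for $y$. By \eqref{FK1},
$\mu_{u+2s}(x+y)\le\mu_u(x''+y'')$, and \eqref{KS} follows from the triangle
inequality for $K_{t-2s}$.

By \eqref{KS} and the triangle inequality for $K_{1/R}$, both $\rho$ and
$\sigma$ are seminorms. Moreover,
$|\lim_\omega\tau(c_j)|\le\lim_\omega\|c_j\|_1=\rho(c)+\sigma(c)$. By the
Hahn--Banach theorem, the functional $(c,c)\mapsto\lim_\omega\tau(c_j)$ extends
from the diagonal to a functional on pairs $(c,d)$ which is dominated by
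$\rho(c)+\sigma(d)$. Its two components are $\tau_0$ and $\tau_1$.
\end{proof}

\section{Isomorphisms of symmetric spaces}

We need a substitute for $\mu_t$ to which Kahane's inequality applies for each
fixed $t$. The average $K_t/t$ is not suitable, because the Hardy operator is
unbounded on $L_1$. For $x\in L_1(\N)+\N$, we define instead
\[
m_t(x)=\Big(\frac1t\int_0^t\mu_s(x)^{1/2}\,ds\Big)^2 .
\]

\begin{lemma}\label{mt}
There is an absolute constant $C_0$ such that the following hold.
\begin{itemize}
\item[(i)] $\mu_t(x)\le m_t(x)\le K_t(x)/t$, and
$m_t(x+y)\le8(m_t(x)+m_t(y))$.
\item[(ii)] $\Ex\,m_t(\sum\e_kx_k)^2\le C_0\big(\Ex\,m_t(\sum\e_kx_k)\big)^2$.
\item[(iii)] $\int_0^\infty m_t(x)m_t(y)\,dt
\le4\int_0^\infty\mu_t(x)\mu_t(y)\,dt$.
\end{itemize}
\end{lemma}

\begin{proof}
The first two inequalities in (i) follow from monotonicity and the
Cauchy--Schwarz inequality. By \eqref{FK1},
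$m_t(x+y)^{1/2}\le2(m_t(x)^{1/2}+m_t(y)^{1/2})$, which gives the third.

Thus $m_t$ is a quasi-norm. Kalton \cite{Ka1} proved that Kahane's inequality,
that is, the equivalence of all moments of Rademacher sums, holds in every
quasi-normed space. The constant can be taken to depend only on the constant in
the quasi-triangle inequality, as one sees by forming $\ell_\infty$-sums. This
gives (ii).

Since $\mu(x)$ and $\mu(y)$ are non-increasing, Chebyshev's integral inequality
gives
\[
m_t(x)m_t(y)\le\Big(\frac1t\int_0^t\big(\mu_s(x)\mu_s(y)\big)^{1/2}ds\Big)^2 .
\]
Now (iii) follows from Hardy's inequality in $L_2$.
\end{proof}

The next proposition is the central step. The columns of an array may be
disjointified in either of two ways: by disjoint ranges of the parameter $t$,
or by orthogonal projections. Testing an ideal on matrices of signs goes back
at least to \cite{KP} and \cite{GL}, where it rules out unconditional
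structure.

\begin{proposition}\label{key}
There is an absolute constant $C_1$ with the following property. Let $E$ and
$F$ be symmetric spaces, let $n$ be a power of $2$, and let $h,L>0$. Suppose
that $a_{kl}\in E(\N)$ and $b_{kl}\in E^\times(\N)$, for $k,l\le n$, satisfy
\begin{equation}\label{array}
\Big\|\sum_{k,l}x_{kl}a_{kl}\Big\|_E\le L\|x\|_{F,h},\qquad
\Big\|\sum_{k,l}x_{kl}b_{kl}\Big\|_{E^\times}\le L\|x\|_{F^\times,h}
\end{equation}
for all real $n\times n$ matrices $x$. Put $A_l=\sum_k\e_ka_{kl}$ and
$B_l=\sum_k\e_kb_{kl}$. Suppose that there are projections $q_l$ and measurable
sets $J_l\subset(0,\infty)$ such that
\begin{equation}\label{mass}
\int_{J_l}\Ex\big[m_t(q_lA_lq_l)\,m_t(q_lB_lq_l)\big]\,dt\ge\frac{nh}8
\qquad(l\le n),
\end{equation}
and that one of the following holds:
\begin{itemize}
\item[(a)] $q_l=\one$ for all $l$, and the sets $J_l$ are pairwise disjoint;
\item[(b)] the projections $q_l$ are mutually orthogonal.
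\end{itemize}
Then
\begin{equation}\label{hilbert}
\frac{\varphi_F(h)}{C_1L^2}|\lambda|_2\le\|\lambda\|_{F,h}
\le C_1L^2\varphi_F(h)|\lambda|_2\qquad(\lambda\in\mathbb C^n).
\end{equation}
\end{proposition}

\begin{proof}
We first claim that, for $U\in E(\N)$ and $V\in E^\times(\N)$,
\begin{equation}\label{D}
\sum_l\int_{J_l}m_t(q_lUq_l)m_t(q_lVq_l)\,dt\le4\|U\|_E\|V\|_{E^\times}.
\end{equation}
In case (a), this follows at once from Lemma~\ref{mt}(iii). In case (b), put
$\Delta(U)=\sum_lq_lUq_l$. By the same lemma and the Hardy--Littlewood
rearrangement inequality, the left side is at most
\[
4\sum_l\int_0^\infty\mu(q_lUq_l)\mu(q_lVq_l)
\le4\int_0^\infty\mu(\Delta U)\mu(\Delta V).
\]
The map $\Delta$ is the average of the contractions
$U\mapsto(\sum\e_lq_l)U(\sum\e_lq_l)$, so \eqref{D} follows.

Let $\lambda,\nu\in\mathbb R_+^n$, and let $(w_{kl})$ be an $n\times n$ matrix
of signs with orthogonal columns. Consider the random matrices
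\[
x=(\e_k\e_l'\lambda_l)_{k,l},\qquad y=(\e_kw_{kl}\e_l'\nu_l)_{k,l}.
\]
The only non-zero singular value of $x$ is $\sqrt n|\lambda|_2$, and the
singular values of $y$ are the numbers $\sqrt n\,\nu_l$. Put
$U=\sum x_{kl}a_{kl}$ and $V=\sum y_{kl}b_{kl}$. By \eqref{array},
\begin{equation}\label{UV}
\|U\|_E\le L\sqrt n\,\varphi_F(h)|\lambda|_2,\qquad
\|V\|_{E^\times}\le L\sqrt n\,\|\nu\|_{F^\times,h}.
\end{equation}

Fix $l$. Let $U'$ be obtained from $U$ by changing the sign of $\e_j'$ for
every $j\ne l$. Then $U'$ has the same distribution as $U$, and
$U+U'=2\e_l'\lambda_lA_l$. By Lemma~\ref{mt}(i),
\[
\lambda_l\,\Ex\,m_t(q_lA_lq_l)\le8\,\Ex\,m_t(q_lUq_l).
\]
The vector $(\e_kw_{kl})_k$ has the same distribution as $(\e_k)_k$, so the
same argument gives
\[
\nu_l\,\Ex\,m_t(q_lB_lq_l)\le8\,\Ex\,m_t(q_lVq_l).
\]
The Cauchy--Schwarz inequality and Lemma~\ref{mt}(ii) now yield, for every $t$,
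\begin{align*}
\lambda_l\nu_l\,\Ex\big[m_t(q_lA_lq_l)m_t(q_lB_lq_l)\big]
&\le C_0\lambda_l\nu_l\,\Ex\,m_t(q_lA_lq_l)\;\Ex\,m_t(q_lB_lq_l)\\
&\le64C_0\,\Ex\,m_t(q_lUq_l)\;\Ex\,m_t(q_lVq_l).
\end{align*}
Integrate over $J_l$ and sum over $l$. Using \eqref{mass}, then \eqref{D} for
independent copies of $U$ and $V$, and then \eqref{UV}, we obtain
\[
\frac{nh}8\sum_l\lambda_l\nu_l
\le256C_0L^2n\,\varphi_F(h)|\lambda|_2\|\nu\|_{F^\times,h}.
\]
By duality, this is the upper estimate in \eqref{hilbert}, with $C_1=2048C_0$.

Exchanging the roles of the two arrays gives
$\|\lambda\|_{F^\times,h}\le C_1L^2\varphi_{F^\times}(h)|\lambda|_2$. The lower
estimate follows, because
$h|\lambda|_2^2\le\|\lambda\|_{F,h}\|\lambda\|_{F^\times,h}$ and
$\varphi_F(h)\varphi_{F^\times}(h)=h$.
\end{proof}

We are ready for the main result. Its first part concerns a single complemented
embedding into an arbitrary semi-finite algebra.

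\begin{theorem}\label{main}
Let $E$ and $F$ be separable symmetric spaces, and let $\M$ be an infinite
dimensional semi-finite factor.
\begin{itemize}
\item[(1)] Suppose that $F(\M)$ is isomorphic to a complemented subspace of
$E(\N)$. Then
\begin{equation}\label{alt}
\big(E\preceq F\ \text{ or }\ L_2\preceq F\big)\quad\text{and}\quad
\big(F\preceq E\ \text{ or }\ F\preceq L_2\big)
\end{equation}
holds for $\preceq_\infty$ if $\M$ is infinite, and for $\preceq_0$ if $\M$ is
of type {\rm II}.
\item[(2)] Suppose that $\N$ is also a factor, and that each of $F(\M)$ and
$E(\N)$ is isomorphic to a complemented subspace of the other. If both factors
are infinite, then $E\approx_\infty F$. If both are of type {\rm II}, then
$E\approx_0F$.
\end{itemize}
In particular, if $E(\M)$ and $F(\M)$ are isomorphic, then $E(\M)=F(\M)$.
\end{theorem}

We first deduce (2) from (1). Suppose that $E\preceq F$ fails. The first half
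of \eqref{alt} gives $L_2\preceq F$. The second half, applied with the two
spaces exchanged, gives $E\preceq L_2$. So $E\preceq F$ after all. By symmetry,
$F\preceq E$ as well.

For (1), let $T:F(\M)\to E(\N)$ and $P:E(\N)\to F(\M)$ be bounded maps with
$PT=\mathrm{id}$. The adjoint $S=P^*$ maps $F^\times(\M)$ into $E^\times(\N)$,
and
\begin{equation}\label{pair}
\tau(T(x)S(y))=\tau(xy)\qquad(x\in F(\M),\ y\in F^\times(\M)).
\end{equation}
Put $L=\max\{\|T\|,\|S\|\}$. From now on we use only $T$, $S$ and \eqref{pair}.
Composing both maps with $z\mapsto z\otimes1$, we may replace $\N$ by
$\N\overline\otimes L_\infty(0,1)$. So we assume that $\N$ has no minimal
projections. There are two cases.

\medskip\noindent
\emph{Case $\M$ of type {\rm II}, for the relation $\preceq_0$.}

If $F\approx_0L_2$, there is nothing to prove. Otherwise there is a power $n$
of $2$ for which \eqref{hilbert} fails with $h=1/n$. Indeed, if it held for all
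such $n$, the choice $\lambda=(1,\dots,1)$ would show that
$\sqrt n\,\varphi_F(1/n)$ is bounded above and below, and $F\approx_0L_2$ would
follow. Fix such an $n$.

Choose a projection $e\in\M$ of trace $1$, and matrix units
$(e_{kl})_{k,l\le n}$ in $e\M e$ with $\sum e_{kk}=e$. For each $N=2^r$, choose
projections $f_{N,1},\dots,f_{N,N}$ of trace $1/N$, with sum $e$, that commute
with all the $e_{kl}$. Let $\mathcal W$ be the set of all sums
$\sum_i\pm f_{N,i}$, as $N$ and the signs vary. Define
\[
\mathcal A_l=\big\{\big(T(e_{kl}w),S(e_{lk}w)\big)_{k\le n}:\
w\in\mathcal W\big\}.
\]

\smallskip\noindent
\emph{Claim: condition \eqref{locnull} fails, both for the first and for the
second coordinates.}

Suppose not. Proposition~\ref{disjoint}, with $\eta=h/2$, gives
$w_1,\dots,w_n\in\mathcal W$ and mutually orthogonal projections $q_l$. Put
$a_{kl}=T(e_{kl}w_l)$ and $b_{kl}=S(e_{lk}w_l)$. By \eqref{pair},
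$\tau(a_{kl}b_{kl})=h$, and therefore
$\operatorname{Re}\tau(q_la_{kl}q_lb_{kl})\ge h/2$. The operator
$W=\sum_le_{ll}w_l$ is a unitary of $e\M e$, and
\[
\sum_{k,l}x_{kl}e_{kl}w_l=\Big(\sum_{k,l}x_{kl}e_{kl}\Big)W,\qquad
\sum_{k,l}x_{kl}e_{lk}w_l=W\sum_{k,l}x_{kl}e_{lk}.
\]
Hence \eqref{array} holds. By Lemma~\ref{mt}(i) and \eqref{FK2},
\begin{align*}
\int_0^\infty\Ex\big[m_t(q_lA_lq_l)m_t(q_lB_lq_l)\big]\,dt
&\ge|\Ex\,\tau(q_lA_lq_lB_l)|\\
&=\Big|\sum_k\tau(q_la_{kl}q_lb_{kl})\Big|\ge\frac{nh}2 .
\end{align*}
Proposition~\ref{key}(b) now gives \eqref{hilbert}, contrary to the choice of
$n$. This proves the claim.

\smallskip

By the claim, there are an index $l$, a finite projection $p$ and $c>0$ such
that
\[
\sum_k\big(\|pT(e_{kl}w)\|_1+\|T(e_{kl}w)p\|_1\big)>c\qquad(w\in\mathcal W).
\]
Average over the signs in $w$. For some $k$ and infinitely many $N$, the
operators $y_i=L^{-1}T(e_{kl}f_{N,i})$, or their adjoints, satisfy
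$\Ex\|p\sum\e_iy_i\|_1>c/(2nL)$. The partial isometries $e_{kl}f_{N,i}$ are
disjoint on both sides, and their supports have trace $1/(nN)$. Hence
$\|\sum\lambda_iy_i\|_E\le\|\lambda\|_{F,1/N}$. Proposition~\ref{small} shows
that $E\preceq_0F$ or $L_2\preceq_0F$.

The same argument for $S$ shows that $E^\times\preceq_0F^\times$ or
$L_2\preceq_0F^\times$. By duality, this is the second half of \eqref{alt}.
\qed

\medskip\noindent
\emph{Case $\M$ infinite, for the relation $\preceq_\infty$.}

Choose matrix units $(e_{\alpha\beta})_{\alpha,\beta\ge1}$ in $\M$ with
$\tau(e_{\alpha\alpha})=1$. Put $a_{\alpha\beta}=T(e_{\alpha\beta})$ and
$b_{\alpha\beta}=S(e_{\beta\alpha})$, so that
$\tau(a_{\alpha\beta}b_{\alpha\beta})=1$. Every $n\times n$ subarray satisfies
\eqref{array} with $h=1$, and so does its transpose. As before, we may assume
that $F\not\approx_\infty L_2$. Fix a power $n$ of $2$ for which
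\eqref{hilbert} fails with $h=1$.

\smallskip\noindent
\emph{Claim: neither $K_1(a_{\alpha\beta})$ nor $K_1(b_{\alpha\beta})$ tends to
zero as $\min(\alpha,\beta)\to\infty$.}

Assume the claim for the moment. Then there is a sequence of positions, in
distinct rows and distinct columns, along which $K_1(a_{\alpha\beta})$ is
bounded below. The corresponding operators $L^{-1}a_{\alpha\beta}$ satisfy the
hypotheses of Proposition~\ref{large} with $(X,Y)=(F,E)$. Likewise, a sequence
of the operators $L^{-1}b_{\alpha\beta}$ satisfies them with
$(X,Y)=(F^\times,E^\times)$. These two applications give \eqref{alt}.

To prove the claim, suppose that one of the two quantities does tend to zero.
Divide $\mathbb N$ into consecutive blocks $I_1,I_2,\dots$ of length $n$, and
write $j(l)$ for the $l$-th element of $I_j$. For each $i$ and each $k,l\le n$,
consider the bounded sequence
\[
c_i^{kl}=\big(a_{i(k),j(l)}\,b_{i(k),j(l)}\big)_{j\ge1}\quad\text{in }L_1(\N).
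\]
With the functionals of Lemma~\ref{split}, we have
$\tau_0(c_i^{kl})+\tau_1(c_i^{kl})=1$. We shall use the inequality
\begin{equation}\label{prod}
\mu_{2t}(AB)\le m_t(A)m_t(B),
\end{equation}
which follows from \eqref{FK1} and Lemma~\ref{mt}(i).

We begin with the columns. Fix $i$ and $l$, and put
\[
A_j=\sum_k\e_ka_{i(k),j(l)},\qquad B_j=\sum_k\e_kb_{i(k),j(l)},\qquad
\Phi_j(t)=\Ex\big[m_t(A_j)m_t(B_j)\big].
\]
Each $\Phi_j$ is integrable, by Lemma~\ref{mt}(iii). We assert that
\begin{equation}\label{noescape}
\lim_{R\to\infty}\lim_{j\to\omega}\int_{\Omega_R^c}\Phi_j\le\frac n8 .
\end{equation}
Otherwise, for every $R$ there are infinitely many $j$ with
$\int_{\Omega_R^c}\Phi_j>n/8$. We can then choose successively
$j_1<\dots<j_n$ and $1=R_0<\dots<R_n$ so that $\Phi_{j_r}$ has integral greater
than $n/8$ over $J_r=\Omega_{R_r}\setminus\Omega_{R_{r-1}}$. Apply
Proposition~\ref{key}(a) to the rows in $I_i$ and the columns
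$j_1(l),\dots,j_n(l)$. This gives \eqref{hilbert}, a contradiction.

Now $\sum_kc_i^{kl}=\Ex(A_jB_j)_j$. So \eqref{prod} and \eqref{noescape} give
\[
\Big|\sum_k\tau_1(c_i^{kl})\Big|\le\Ex\,\sigma\big((A_jB_j)_j\big)\le\frac n4 .
\]
Summing over $l$, we obtain $|\sum_{k,l}\tau_0(c_i^{kl})|\ge3n^2/4$. Hence for
each $i$ there is an index $k_i$ such that
\begin{equation}\label{row}
\Big|\sum_l\tau_0(c_i^{k_il})\Big|\ge\frac{3n}4 .
\end{equation}

We pass to the rows. Let $\alpha_i=i(k_i)$, and put
\[
\Psi_{ij}(t)=\Ex\Big[m_t\Big(\sum_l\e_la_{\alpha_i,j(l)}\Big)\,
m_t\Big(\sum_l\e_lb_{\alpha_i,j(l)}\Big)\Big].
\]
Average over the signs as above, this time using $|\tau_0|\le\rho$. From
\eqref{row} and \eqref{prod} we deduce
\begin{equation}\label{tight}
\lim_{R\to\infty}\lim_{j\to\omega}\int_{\Omega_R}\Psi_{ij}\ge\frac{3n}8
\qquad\text{for every }i.
\end{equation}
On the other hand, $m_t\le RK_1$ for $t\ge1/R$. Thus, on $\Omega_R$,
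\[
\Psi_{ij}\le R^2\sum_lK_1(a_{\alpha_i,j(l)})\sum_lK_1(b_{\alpha_i,j(l)}).
\]
One of these two sums tends to zero as $\min(i,j)\to\infty$, and the other is
bounded. Therefore
\begin{equation}\label{moving}
\lim_{i\to\infty}\lim_{j\to\omega}\int_{\Omega_R}\Psi_{ij}=0
\qquad\text{for every }R.
\end{equation}
Using \eqref{moving} and \eqref{tight} in turn, choose $i_1<\dots<i_n$ and
$1=R_0<\dots<R_n$ such that
\[
\lim_{j\to\omega}\int_{\Omega_{R_{r-1}}}\Psi_{i_rj}<\frac n8,\qquad
\lim_{j\to\omega}\int_{\Omega_{R_r}}\Psi_{i_rj}>\frac n4\qquad(r\le n).
\]
There is a single $j$ such that, for every $r\le n$, the integral of
$\Psi_{i_rj}$ over $\Omega_{R_r}\setminus\Omega_{R_{r-1}}$ exceeds $n/8$. Apply
Proposition~\ref{key}(a) to the transpose of the subarray with rows
$\alpha_{i_1},\dots,\alpha_{i_n}$ and columns in $I_j$. Once more we obtain
\eqref{hilbert}, a contradiction. This proves the claim and the theorem.
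\qed

\medskip

Together with Remarks~\ref{extend}, the theorem answers the question of the
introduction.

\begin{corollary}\label{Pel}
Let $E$ and $F$ be separable symmetric sequence spaces. The following are
equivalent:
\begin{itemize}
\item[(1)] $C_E$ is isomorphic to $C_F$;
\item[(2)] each of $C_E$ and $C_F$ is isomorphic to a complemented subspace of
the other;
\item[(3)] $E=F$, with equivalent norms.
\end{itemize}
The same equivalences hold for $E(\M)$ and $F(\M)$, where $\M$ is a factor of
type {\rm II}$_1$ or {\rm II}$_\infty$ and $E,F$ are separable rearrangement
invariant spaces on $(0,\tau(\one))$.
\end{corollary}

The next application compares algebras of different types. For the Schatten
classes and $L_p$-spaces with the same index, stronger non-embedding results
are known (see \cite{HRS}).

\begin{corollary}
Let $G$ be a separable symmetric sequence space, and let $H$ be a separable
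rearrangement invariant space on $(0,1)$.
\begin{itemize}
\item[(1)] If $\tau(\one_{\N})=1$ and $C_G$ is isomorphic to a complemented
subspace of $H(\N)$, then $G=\ell_2$.
\item[(2)] If $\M$ is a factor of type {\rm II}$_1$ and $H(\M)$ is isomorphic
to a complemented subspace of $C_G$, then $H=L_2(0,1)$.
\end{itemize}
\end{corollary}

\begin{proof}
Extend $G$ and $H$ to $(0,\infty)$ as in Remarks~\ref{extend}. In (1), the
space $E$ that extends $H$ satisfies $E\approx_\infty L_2$. So \eqref{alt}
shows that the space $F$ that extends $G$ satisfies $F\approx_\infty L_2$. The
proof of (2) is the same, with $\approx_0$ in place of $\approx_\infty$.
\end{proof}

Finally, we show that separability cannot be omitted. The construction uses a
universal $\ell_\infty$-sum of finite dimensional spaces, in the manner of
Johnson \cite{Jo}.

\begin{proposition}
There are pairwise distinct symmetric sequence spaces $E_\theta\subset c_0$,
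$0<\theta<1$, with the Fatou property, such that the ideals $C_{E_\theta}$ are
all isomorphic.
\end{proposition}

\begin{proof}
Choose symmetric norms $G_k$ on $\mathbb C^{n_k}$, normalized on the unit
vectors, with two properties. Each of them occurs infinitely often in the
sequence, and every normalized symmetric norm on any $\mathbb C^n$ is
$2$-equivalent to one of them. The space $Z=(\sum_kC_{G_k})_{\ell_\infty}$ is
then isometric to $\ell_\infty(Z)$. Let
\[
n_k^*=\max_{j\le k}n_j,\qquad d_1=1,\qquad d_{k+1}=d_k(2^kn_k^*)^k .
\]
Fix $\theta$. For an operator $y$ on $\ell_2$ with singular numbers $s_r(y)$,
put
\[
N_k(y)=d_k^\theta\,\Big\|\Big(\frac1{d_k}\sum_{r=(i-1)d_k+1}^{id_k}s_r(y)
\Big)_{i\le n_k}\Big\|_{G_k}.
\]
Each $N_k$ is a unitarily invariant norm. It is monotone for $\sm$ and lower
semicontinuous for the weak operator topology. So $\sup_kN_k$ is the norm of an
ideal $C_{E_\theta}$, where $E_\theta$ has the Fatou property. Since
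$d_k^\theta s_{d_k}(y)\le N_k(y)$, we have $E_\theta\subset c_0$.

For $x$ in the unit ball of $C_{G_k}$, let
$u_k(x)=d_k^{-\theta}x\otimes\one_{d_k}$. Then $N_k(u_k(x))=\|x\|_{G_k}$, and
\[
N_l(u_k(x))\le
\begin{cases}
n_l(d_l/d_k)^\theta\le n_{k-1}^*(d_{k-1}/d_k)^\theta,&l<k,\\[2pt]
n_k(d_k/d_l)^{1-\theta}\le n_k^*(d_k/d_{k+1})^{1-\theta},&l>k.
\end{cases}
\]
The last bounds do not depend on $l$ and are summable in $k$. Hence
$J((x_k)_k)=\bigoplus_ku_k(x_k)$ defines a bounded map from $Z$ into
$C_{E_\theta}$.

For $y\in C_{E_\theta}$, compress $y$ to the $k$-th block and take the
normalized partial trace over the second tensor factor. This produces a matrix
$Q_k(y)$ such that $Q_k(y)\otimes\one_{d_k}\sm y$. Consequently,
$d_k^\theta\|Q_k(y)\|_{G_k}\le N_k(y)$, and $y\mapsto(d_k^\theta Q_k(y))_k$ is a
contractive left inverse of $J$. Thus $Z$ is complemented in $C_{E_\theta}$.

Conversely, let $p_n$ be the projection onto the first $n$ coordinates. The map
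$y\mapsto(p_nyp_n)_n$ sends $C_{E_\theta}$ into
$(\sum_np_nC_{E_\theta}p_n)_{\ell_\infty}$. The weak operator limit along
$\omega$ is a contractive left inverse. This $\ell_\infty$-sum is isomorphic to
a complemented subspace of $Z$, by the choice of the $G_k$. Since $Z$ is
isomorphic to $\ell_\infty(Z)$, Pe\l czy\'nski's decomposition method shows
that $C_{E_\theta}$ is isomorphic to $Z$.

A projection of rank $d_k$ has norm between $d_k^\theta$ and
$\|J\|d_k^\theta$ in $C_{E_\theta}$. So the spaces $E_\theta$ are pairwise
distinct.
\end{proof}

\end{document}
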